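\documentclass[11pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}{Example}
\newtheorem{defn}{Definition}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mincut}{\mathrm{mincut}}

\begin{document}

\title{Rigidity in the Plane and Optimal Sparse Subgraphs\\ in Almost-Linear Time via Primary Minimum Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of deciding whether a graph with $n$ vertices and $m$ edges is generically rigid in the plane. Algorithms taking $O(n^2)$ time have been known since the 1980s, and to our knowledge no subquadratic algorithm has been found, even for $m=O(n)$. We give a deterministic algorithm that takes $m^{1+o(1)}$ time. Within the same time we find the rigid components, the redundant edges and a minimum-weight minimally rigid spanning subgraph, and we decide generic global rigidity. More generally, for all $0\le\ell<2k$ we find a minimum-weight base of the $(k,\ell)$-count matroid in $k^{O(1)}m^{1+o(1)}$ time. The approach uses primary minimum cuts, which Guang and Yeung also used in network error correction coding. We describe the components of a sparse graph by the primary minimum cuts of a family of networks of near-linear total size, and we compute all these cuts at once. After the edges dominated by these cuts have been discarded, one maximum flow and a pruning step recover a fixed fraction of the missing rank. Apart from the maximum flow computations, all the algorithms take near-linear time.
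\end{abstract}

\section{Introduction}

In 1864, Maxwell~\cite{Maxwell} studied the stiffness of a frame of bars and joints by counting its degrees of freedom. For generic frames in the plane, counting gives a complete answer, as was proved by Pollaczek-Geiringer~\cite{PG} in 1927 and again by Laman~\cite{Laman} in 1970. A graph on $n\ge2$ vertices is generically rigid in the plane if and only if it contains $2n-3$ edges of which at most $2|X|-3$ lie inside any set $X$ of two or more vertices. In 1982, Lov\'asz and Yemini~\cite{LY} gave a min-max formula for the rank of the associated matroid. Later, Hendrickson~\cite{Hendrickson}, Connelly~\cite{Connelly}, and Jackson and Jord\'an~\cite{JJ} characterized the graphs that are generically \emph{globally} rigid in the plane, i.e., whose generic realizations are determined up to congruence by their edge lengths.

Replacing $2|X|-3$ by $k|X|-\ell$, where $0\le\ell<2k$, gives the $(k,\ell)$-\emph{count matroid}~\cite{Lorea,LS}. For $\ell=k$, its independent sets are the unions of $k$ forests~\cite{NW}. The basic computational task is to find a base of this matroid, preferably one of minimum weight. For $(k,\ell)=(2,3)$, this is the task performed in simulations of rigidity percolation~\cite{JT,JH}, and it underlies the test of whether a sensor network in generic position can be located from distance measurements. The graphs in these applications are large and have few edges per vertex, so it is natural to ask whether the classical quadratic running time is necessary.

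\subsection{Related Works}

In this subsection, $k$ is a constant. Quadratic algorithms for rigidity in the plane were given by Imai~\cite{Imai}, Gabow and Westermann~\cite{GW}, and Hendrickson~\cite{Hendrickson}. The pebble game of Jacobs and Hendrickson~\cite{JH} has become the standard method. It was developed further by Berg and Jord\'an~\cite{BJ} and extended to all count matroids by Lee and Streinu~\cite{LS}. De\'ak and Madarasi~\cite{DM1} gave an $O(n^2+m)$ implementation of the weighted version once the edges are sorted. These algorithms insert the edges one at a time, and each insertion may search the whole graph. We know of no better bound for the rank when $k<\ell<2k$, or for the rigid components or global rigidity of a general graph.

Faster algorithms exist for two narrower problems. The first is to test whether the \emph{whole} edge set is independent. For $(k,\ell)=(2,3)$ this takes subquadratic time~\cite{GW,DK}, and De\'ak and Madarasi~\cite{DM2} recently obtained almost-linear time for all $0\le\ell<2k$. Such a test does not decide the rigidity of a graph with more than $2n-3$ edges. We borrow from~\cite{DM2} the idea of combining rooted connectivity with centroid decompositions of forests. The second problem is the case $\ell=k$. Here the classical weighted algorithm of Roskind and Tarjan~\cite{RT} is quadratic, while Arkhipov and Kolmogorov~\cite{AK} solved the unweighted problem in almost-linear time. Their algorithm alternates a maximum flow computation with the extraction of an independent set, and ours follows this outline.

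Our terminology for cuts comes from network coding. Guang and Yeung~\cite{GY18,GY21} call a minimum cut \emph{primary} if it separates the terminal from all the competing minimum cuts. They observed that many error patterns share one primary minimum cut, and that a requirement imposed on this cut settles all the patterns it dominates. Their algorithm finds one primary cut, removes the dominated patterns, and repeats. Extreme minimum cuts also appear in the work of Picard and Queyranne~\cite{PQ}, and Gabow~\cite{Gabow95,Gabow16} developed representations of all the minimum cuts of a rooted network, with applications to rigidity. The two network routines that we use, Propositions~\ref{prop:primary} and~\ref{prop:clusters}, are simple consequences of Gabow's approach; we prove them for completeness.

Finding rigid components can be phrased as computing many small connectivities from one source. For acyclic networks, network coding does this in near-linear time~\cite{CLL}. The extension to cyclic networks in~\cite{HJS} is approximate, whereas rigidity requires distinguishing connectivity $3$ from connectivity $4$. We avoid the general connectivity problem by using only networks in which the cuts of interest are the smallest cuts of the entire network.

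\subsection{Contributions and Organization of the Paper}

We show that a minimum-weight base of the $(k,\ell)$-count matroid, its components, and the set of edges that lie in circuits can all be found deterministically in $k^{O(1)}m^{1+o(1)}$ time, for every $0\le\ell<2k$. In particular, rigidity and global rigidity in the plane can be decided in $m^{1+o(1)}$ time. Since the input has size $m$, the exponent is optimal.

We treat the two ends of a candidate edge as a pattern. The edge is useless for a given independent set exactly when this pattern is dominated by a primary minimum cut in one of our networks, so all the useless edges can be discarded together. Every obstruction that the remaining edges can create then involves several of them. As a result, a set of edges chosen by a maximum flow can be made independent while keeping at least a $1/(\ell+1)$ fraction of it. To handle weights, we replace a dominated region by a small graph that has the same effect on the other edges.

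Section~\ref{sec:pre} fixes the notation and states the results that we quote. Section~\ref{sec:rev} translates sparsity into the language of networks. Section~\ref{sec:comp} characterizes the components by primary minimum cuts and computes them. Section~\ref{sec:main} contains the main theorems, and Section~\ref{sec:concl} concludes the paper. Two routine proofs are placed in the appendices.

\section{Preliminaries}\label{sec:pre}

\subsection{Sparsity Model}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and $m$ edges, without loops or isolated vertices. Parallel edges are allowed. Fix integers $k\ge1$ and $0\le\ell<2k$. For an edge set $F$, let $V(F)$ be the set of its end vertices, and let $F[X]$ be the set of edges of $F$ that lie \emph{inside} $X$, i.e., have both ends in $X$. The notation $\tO(\cdot)$ hides factors polynomial in $k$ and $\log m$.

\begin{defn}
Let $0\le j<2k$. An edge set $F$ is \emph{$j$-sparse} if $|F[X]|\le k|X|-j$ for every vertex set $X$ with $|X|\ge2$. If $F$ is $j$-sparse, a set $X$ with $|X|\ge2$ and $|F[X]|=k|X|-j$ is \emph{$j$-tight} in $F$. The maximal $j$-tight sets are the \emph{$j$-components} of $F$.
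\end{defn}

Equivalently, $F$ is $j$-sparse if $|F'|\le k|V(F')|-j$ for all nonempty $F'\subseteq F$. The $\ell$-sparse sets are the independent sets of the $(k,\ell)$-count matroid~\cite{Lorea,LS}. The terms base, rank and circuit always refer to this matroid. An edge is \emph{redundant} if it lies in a circuit of $E$. We drop the prefix $j$ when it is clear from the context.

\begin{prop}\label{prop:tight}
Let $F$ be $j$-sparse.
\begin{enumerate}
\item If $X$ and $Y$ are tight and $|X\cap Y|\ge2$, then $X\cap Y$ and $X\cup Y$ are tight. Hence two components share at most one vertex, and each tight set lies in exactly one component.
\item Each vertex of a tight set $X$ is an end of an edge in $F[X]$.
\item For an edge $f\notin F$, the set $F+f$ is $j$-sparse if and only if $f$ lies inside no component. Otherwise there is a smallest tight set $T(f)$ containing both ends of $f$, and for $j=\ell$ the unique circuit in $F+f$ is $F[T(f)]+f$.
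\end{enumerate}
\end{prop}
\begin{IEEEproof}
See Appendix~\ref{app:tight}.
\end{IEEEproof}

\subsection{Networks and Primary Minimum Cuts}

A \emph{network} $N$ is a directed multigraph on $W\cup\{s\}$, where the source $s\notin W$ has no entering arcs. Cycles are allowed. For $U\subseteq W$, let $d(U)$ be the number of arcs entering $U$. We say that $N$ is \emph{$r$-connected} if $d(U)\ge r$ for all nonempty $U\subseteq W$. In that case, a nonempty set $U\subseteq W$ with $d(U)=r$ is \emph{critical}. Counting arcs gives
\begin{equation}\label{eq:submod}
d(U)+d(U')=d(U\cup U')+d(U\cap U')+e(U,U'),
\end{equation}
where $e(U,U')$ is the number of arcs between $U\setminus U'$ and $U'\setminus U$, in either direction. So if two critical sets intersect, then their union and intersection are critical and $e(U,U')=0$.

\begin{defn}
A \emph{primary set} of an $r$-connected network is a maximal critical set.
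\end{defn}

By~\eqref{eq:submod}, the primary sets are pairwise disjoint. A \emph{pattern} is a nonempty set $\rho\subseteq W$, and $\mincut(\rho)=\min\{d(U):\rho\subseteq U\subseteq W\}$. Then
\begin{equation}\label{eq:dom}
\mincut(\rho)=r\quad\Longleftrightarrow\quad \rho\text{ is contained in a primary set}.
\end{equation}
When this holds, the arcs entering the primary set form the minimum cut for $\rho$ that is closest to $s$. This is the primary minimum cut of $\rho$ in the sense of~\cite{GY18,GY21}. There is also a smallest critical set containing $\rho$, which we denote by $K(\rho)$.

We quote two algorithmic results.

\begin{thm}[Gabow~\cite{Gabow95}]\label{thm:gabow}
Let $N$ be an $r$-connected network with $a$ arcs, where $r\ge1$. In $O(ra\log(a+1))$ time one can find disjoint arc sets $T_1,\dots,T_r$ such that each $T_i$ is a spanning tree of $W\cup\{s\}$ when directions are ignored, and exactly $r$ arcs of $T_1\cup\dots\cup T_r$ enter each vertex of $W$.
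\end{thm}

\begin{thm}[van den Brand \textit{et al.}~\cite{flow}]\label{thm:flow}
An integral maximum flow in a directed graph with $a$ arcs and polynomially bounded integer capacities can be found deterministically in $a^{1+o(1)}$ time.
\end{thm}

We call the arcs of $T_1\cup\dots\cup T_r$ \emph{tree arcs} and the others \emph{free arcs}. For $r=0$, all arcs are free.

\section{Sparsity Revisited}\label{sec:rev}

\subsection{The Network of an Orientation}

An orientation of an edge set is \emph{admissible} if every vertex has in-degree at most $k$. By Hall's theorem, an edge set has an admissible orientation if and only if it is $0$-sparse. Its subsets inherit this orientation.

Let $F$ be an admissibly oriented edge set with $V(F)\subseteq W$. Add a source $s$, and add parallel arcs from $s$ until every vertex of $W$ has in-degree exactly $k$. The added arcs are the pebbles of the pebble game. In the resulting network $N(F)$,
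\begin{equation}\label{eq:pebble}
d(U)=k|U|-|F[U]|,\qquad U\subseteq W.
\end{equation}
If $F$ is $j$-sparse and $j\le k$, then $N(F)$ is $j$-connected, and the $j$-tight sets are its critical sets of size at least two. So the $j$-components are its primary sets of size at least two.

This description fails when $j>k$, and in particular for rigidity. Single vertices then have smaller cuts than the tight sets do, and components may overlap.

\subsection{Pinning a Vertex}\label{sec:pin}

Let $k<j<2k$, and let $F$ be $j$-sparse and admissibly oriented. Then $N(F)$ is $k$-connected, and the $k$ trees of Theorem~\ref{thm:gabow} use all its arcs. Deleting $s$ from these trees partitions $F$ into forests $F_1,\dots,F_k$ on $V(F)$.

A \emph{centroid} of a tree is a vertex whose removal leaves subtrees with at most half of the vertices each. For each tree of each $F_i$, with vertex set $W$, choose a centroid $c$ and record the \emph{piece} $(W,c)$. Then delete $c$ and continue recursively in the remaining subtrees. The recursion has depth $O(\log n)$, and the pieces of one forest at one depth are disjoint. Hence every vertex lies in $O(k\log n)$ pieces, and all pieces can be found in $\tO(|F|)$ time.

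Each piece $(W,c)$ with $|W|\ge2$ defines a network. Root every tree of each of the forests $F_1[W],\dots,F_k[W]$, taking $c$ as the root whenever the tree contains $c$, and orient the edges away from the roots. This is an admissible orientation of $F[W]$ in which no edge enters $c$. Form $N(F[W])$ on the vertex set $W$, and delete $c$ with all its arcs. Call the result $N(W,c)$.

\begin{prop}\label{prop:pin}
The network $N(W,c)$ is $(j-k)$-connected. A nonempty set $U\subseteq W-c$ is critical in it if and only if $U+c$ is $j$-tight in $F$.
\end{prop}
\begin{IEEEproof}
Before $c$ is deleted, exactly $k|U|$ arcs have their head in $U$. Since no edge is oriented toward $c$, those among them with tail in $U+c$ are exactly the edges of $F[U+c]$. Therefore, in $N(W,c)$,
\[
d(U)=k|U|-|F[U+c]|=\big(k|U+c|-|F[U+c]|\big)-k\ge j-k,
\]
with equality if and only if $U+c$ is tight.
\end{IEEEproof}

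\begin{example}\label{ex:bowtie}
Let $k=2$ and $j=3$, and let $F$ consist of two triangles $cab$ and $cxy$. Take $F_1=\{ca,cb,cx,cy\}$ and $F_2=\{ab,xy\}$. In $N(F)$, each triangle has $d=3$, their intersection has $d=2$, and their union has $d=4$. The first piece of $F_1$ has $W=V(F)$ and centroid $c$. Its network consists of the paths $s\to a\to b$ and $s\to x\to y$. This network is $1$-connected, and its primary sets are $\{a,b\}$ and $\{x,y\}$. Adding $c$ to them gives the two components.
\end{example}

\section{Characterization of Components by Primary Minimum Cuts}\label{sec:comp}

\subsection{The Characterization}

We keep the setting of Section~\ref{sec:pin}. Let $\mathcal L$ be the list of all sets $U+c$, where $(W,c)$ is a piece and $U$ is a primary set of $N(W,c)$.

\begin{thm}\label{thm:char}
Every member of $\mathcal L$ is $j$-tight, and every $j$-component of $F$ is a member of $\mathcal L$.
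\end{thm}

The proof rests on the fact that the pieces cover all the tight sets.

\begin{lemma}\label{lem:cover}
For every $j$-tight set $X$, there is a piece $(W,c)$ with $c\in X\subseteq W$.
\end{lemma}
\begin{IEEEproof}
The forest $F_i[X]$ on $X$ has $|X|-|F_i[X]|$ trees. Summing over $i$ gives $k|X|-|F[X]|=j<2k$ trees in total. So some $F_i[X]$ is a single tree, and $X$ lies in one tree of $F_i$. As long as the current centroid is outside $X$, the set $X$ stays within one of the remaining subtrees. The first piece in this descent whose centroid lies in $X$ is as required.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:char}]
The first claim is part of Proposition~\ref{prop:pin}. Let $X$ be a component, and take the piece given by Lemma~\ref{lem:cover}. Then $X-c$ is critical in $N(W,c)$, so it lies in a primary set $U$. The set $U+c$ is tight and contains $X$, and hence equals $X$.
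\end{IEEEproof}

\subsection{Efficient Algorithm for Computing All Primary Sets}

Finding the primary minimum cuts one at a time would take quadratic time. We find them together, using the trees of Theorem~\ref{thm:gabow}.

\begin{lemma}\label{lem:crit}
In an $r$-connected network, a nonempty set $U\subseteq W$ is critical if and only if every $T_i[U]$ is connected and no free arc enters $U$.
\end{lemma}
\begin{IEEEproof}
The number of tree arcs entering $U$ is $r|U|-\sum_i|T_i[U]|=\sum_i(|U|-|T_i[U]|)$. The $i$th term is the number of trees in $T_i[U]$, which is at least $1$.
\end{IEEEproof}

\begin{prop}\label{prop:primary}
All the primary sets of an $r$-connected network with $a$ arcs and $r\le k$ can be found in $\tO(a+|W|)$ time.
\end{prop}
\begin{IEEEproof}
If $r=0$, the only possible primary set is the set of vertices not reachable from $s$. Let $r\ge1$. We maintain forests $T_i'\subseteq T_i$ and a set of \emph{dead} vertices. Initially $T_i'=T_i$ and only $s$ is dead. An arc is \emph{broken} if one of its ends is dead, or if its ends lie in different trees of some $T_i'$. We apply the following rules until neither changes anything.
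\begin{itemize}
\item Delete a broken tree arc from its forest.
\item Declare the head of a broken free arc dead.
\end{itemize}

Let $U$ be critical. We claim that no vertex of $U$ ever dies and no tree arc inside $U$ is ever deleted. While this holds, Lemma~\ref{lem:crit} shows that $U$ lies in one tree of each $T_i'$, so no arc inside $U$ is broken. The lemma also shows that every free arc with head in $U$ lies inside $U$. Thus neither rule can violate the claim.

At termination, no remaining tree arc is broken. So the dead vertices are isolated, and all the forests $T_i'$ induce the same partition of the other vertices. Each class is connected in every $T_i$. A free arc with head in a class is not broken, so its tail is in the same class. By Lemma~\ref{lem:crit}, every class is critical. Since every critical set lies in a class, the classes are the primary sets.

To implement the rules, label each vertex by its tree in each $T_i'$. After a deletion, traverse the two new trees in alternation until the smaller one is exhausted, as in~\cite{ES}. Give its vertices a new label, and inspect all the arcs of the network at these vertices. When a vertex dies, inspect its arcs as well. This detects every arc that becomes broken. For each $i$, a vertex is relabeled $O(\log(|W|+1))$ times, which gives the time bound.
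\end{IEEEproof}

\begin{thm}\label{thm:comp}
Let $0\le j<2k$, let $F$ be a $j$-sparse set with an admissible orientation, and let $Q$ be any edge set. In $\tO(|F|+|Q|)$ time one can find the $j$-components of $F$ and, for each edge of $F\cup Q$, the component inside which it lies, if there is one.
\end{thm}
\begin{IEEEproof}
For $j\le k$, apply Proposition~\ref{prop:primary} to $N(F)$. Now let $j>k$. For each forest and each depth, one scan of $F\cup Q$ distributes the edges among the pieces inside which they lie. The networks $N(W,c)$ have total size $\tO(|F|)$, so Proposition~\ref{prop:primary} gives $\mathcal L$ in $\tO(|F|)$ time. Within a piece, the primary sets are disjoint. An edge therefore lies inside at most one of the sets $U+c$ of that piece, and this set can be read off from its ends.

Assign to each edge the largest member of $\mathcal L$ inside which it lies, breaking ties by position in the list. By Theorem~\ref{thm:char} and Proposition~\ref{prop:tight}, this member is the component containing the edge, and an edge with no such member lies inside no component. Every component contains an edge of $F$, so all components are found.
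\end{IEEEproof}

\section{Running Time Reduction for Count Matroids}\label{sec:main}

\subsection{Computing a Base}

\begin{thm}\label{thm:base}
Given an $\ell$-sparse set $I\subseteq E$, a base of $E$ containing $I$, together with an admissible orientation of it, can be found in $\tO(m)$ time plus $O(k\log(m+1))$ maximum flow computations on graphs with $O(m)$ arcs.
\end{thm}

The algorithm first enlarges $I$ to a $0$-sparse set, and then restores sparsity one unit at a time. The next lemma performs one such step.

\begin{lemma}\label{lem:prune}
Let $0\le j\le2k-2$, let $H$ be $j$-sparse and admissibly oriented, and let $I\subseteq H$ be $(j+1)$-sparse. The sets $H[X]$, where $X$ ranges over the minimal $j$-tight sets of $H$, are pairwise disjoint. In $\tO(|H|)$ time one can find a set $R\subseteq H\setminus I$ consisting of one edge from each of them. The set $H\setminus R$ is $(j+1)$-sparse.
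\end{lemma}
\begin{IEEEproof}
If two minimal tight sets share an edge, then their intersection is tight, so they coincide. Every tight set contains a minimal one, so $H\setminus R$ is $(j+1)$-sparse for any $R$ as described.

Write $H\setminus I=\{e_1,\dots,e_p\}$. Since $I$ is $(j+1)$-sparse, some $e_t$ lies inside each minimal tight set $X$. Call the largest such $t$ the \emph{index} of $X$. We compute $R=\{e_t: t\text{ is an index}\}$, assuming $p\ge1$.

Observe that a set $Y$ is tight in a subset $H'\subseteq H$ if and only if it is tight in $H$ and $H[Y]\subseteq H'$. We use a recursive procedure on pairs $(H',[a,b])$, starting with $(H,[1,p])$, and we maintain the following invariant.
\begin{quote}
A minimal tight set $X$ of $H$ satisfies $H[X]\subseteq H'$ if and only if its index lies in $[a,b]$.
\end{quote}
If $a=b$, the invariant shows that $e_a\in R$ if and only if $H'$ has a component. Otherwise, let $t=\lfloor(a+b)/2\rfloor$ and $H''=H'\setminus\{e_{t+1},\dots,e_b\}$. Let $L$ be the set of edges of $H''$ that lie inside components of $H''$. We recurse on $(L,[a,t])$ and $(H'\setminus L,[t+1,b])$.

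To check the invariant, let $X$ be a minimal tight set with $H[X]\subseteq H'$. If its index is at most $t$, then $X$ is tight in $H''$, so $H[X]\subseteq L$. Suppose that its index exceeds $t$, and that an edge of $H[X]$ lies inside a component $Y$ of $H''$. Then $X\cap Y$ is tight in $H$, and minimality gives $X\subseteq Y$. Thus $H[X]\subseteq H[Y]\subseteq H''$, which contradicts the assumption on the index. Hence $H[X]\subseteq H'\setminus L$ in this case. As $H[X]$ is nonempty, the invariant holds for both calls.

The edge sets at each depth of the recursion are disjoint, and the depth is $O(\log(p+1))$. Theorem~\ref{thm:comp} gives the time bound.
\end{IEEEproof}

\medskip
\noindent\textbf{Algorithm 1} (extending $I$ to a base). Find an admissible orientation of $I$, and repeat the following round.
\begin{enumerate}
\item By Theorem~\ref{thm:comp}, find the set $Q$ of edges of $E\setminus I$ that lie inside no $\ell$-component of $I$. If $Q=\emptyset$, return $I$.
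\item Find a largest $0$-sparse set $H_0$ with $I\subseteq H_0\subseteq I\cup Q$, with an admissible orientation.
\item For $j=0,\dots,\ell-1$, apply Lemma~\ref{lem:prune} to $H_j$ and $I$, and delete the resulting set to obtain $H_{j+1}$.
\item Replace $I$ by $H_\ell$.
\end{enumerate}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:base}]
We first implement Step~2. Join a source to a node for each edge of $I\cup Q$, and join this node to the two ends of the edge, all with capacity $1$. Join each vertex to a sink with capacity $\min\{k,m\}$. Integral flows correspond to admissibly oriented subsets of $I\cup Q$. Start with the flow that represents $I$, and add a maximum flow of the residual graph from which the arcs entering the source have been removed. The result is a maximum flow that still uses every edge of $I$. The initial orientation of $I$ is found by one flow computation of the same kind.

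By Lemma~\ref{lem:prune}, each $H_j$ is $j$-sparse and contains $I$. By Proposition~\ref{prop:tight}, the algorithm stops exactly when $I$ is a base. It remains to bound the number of rounds.

Let $\delta$ be the rank of $E$ minus $|I|$ at the start of a round, and call the edges outside $I$ \emph{new}. A base containing $I$ is a $0$-sparse subset of $I\cup Q$. Hence $|H_0\setminus I|\ge\delta$.

Let $j<\ell$, and let $X$ be a minimal $j$-tight set of $H_j$. It contains a new edge, and this edge belongs to $Q$. By Step~1, $X$ is therefore not $\ell$-tight in $I$, i.e., $|I[X]|\le k|X|-\ell-1$. It follows that $H_j[X]$ contains at least $\ell-j+1$ new edges. The sets $H_j[X]$ are disjoint, and one edge is deleted from each. Thus
\[
|H_{j+1}\setminus I|\ge\frac{\ell-j}{\ell-j+1}\,|H_j\setminus I|.
\]
Multiplying these inequalities over $j=0,\dots,\ell-1$, we obtain
\begin{equation}\label{eq:progress}
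|H_\ell\setminus I|\ge\frac{\delta}{\ell+1}.
\end{equation}
So each round multiplies $\delta$ by at most $\ell/(\ell+1)$, and there are $O(k\log(m+1))$ rounds. Each takes $\tO(m)$ time apart from its flow computation.
\end{IEEEproof}

\begin{example}
Let $(k,\ell)=(2,3)$, and let $I$ be the pair of triangles in Example~\ref{ex:bowtie}. Let the other edges be $ax$, $by$ and $ay$, in this order. All three belong to $Q$ and to $H_0$, which has nine edges on five vertices. There is no $0$-tight set, so $H_1=H_0$. The only $1$-tight set of $H_1$ is the whole vertex set, and $ay$ is deleted. Now $H_2$ is a wheel with hub $c$. Its only $2$-tight set is again the whole vertex set, and $by$ is deleted. The remaining set $I+ax$ has $2\cdot5-3$ edges and is a base.
\end{example}

\subsection{Computing a Minimum-Weight Base}

In this subsection, sparse and tight mean $\ell$-sparse and $\ell$-tight. The \emph{greedy extension} of a sparse set $J$ by a list $A$ scans $A$ in order and accepts an edge whenever adding it keeps the current set sparse. If $J=\emptyset$ and $A$ lists $E$ by increasing weight, the result is a minimum-weight base.

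\begin{thm}\label{thm:weight}
For any ordering of $E$, the greedy extension of $\emptyset$ by $E$ can be found in $\tO(m)$ time plus maximum flow computations on graphs with $\tO(m)$ arcs in total. In particular, a minimum-weight base can be found deterministically in $k^{O(1)}m^{1+o(1)}$ time.
\end{thm}

We divide the list in halves, as Tarjan~\cite{Tarjan} did for strong components. Our components overlap, so they cannot be contracted to vertices. We replace them by standard graphs instead. Call a nonempty sparse edge set $J$ \emph{full} if $|J|=k|V(J)|-\ell$.

\begin{lemma}\label{lem:replace}
Let $J$ and $J'$ be full, and let $A$ be an edge set disjoint from both, with $V(A)\cap V(J)=V(A)\cap V(J')$. Then $J\cup A$ is sparse if and only if $J'\cup A$ is sparse.
\end{lemma}
\begin{IEEEproof}
We show that $J\cup A$ is sparse if and only if $A$ is sparse and
\begin{equation}\label{eq:outside}
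|A'|\le k\,|V(A')\setminus V(J)|\qquad\text{for all }A'\subseteq A.
\end{equation}
This suffices, because the condition depends on $J$ only through $V(A)\cap V(J)$. Necessity follows from the sparsity inequality for $J\cup A'$. Conversely, for a nonempty $J_0\subseteq J$ and any $A'\subseteq A$, condition~\eqref{eq:outside} gives
\[
|J_0|+|A'|\le k|V(J_0)|-\ell+k|V(A')\setminus V(J)|\le k|V(J_0\cup A')|-\ell .
\]
\end{IEEEproof}

For $P\subseteq V$, define an edge set $\Gamma(P)$ as follows. Take a complete graph on $2k$ new vertices, called the \emph{core}. Delete $\ell-k$ of its edges if $\ell\ge k$, and add $k-\ell$ parallel edges to it if $\ell<k$. Then join each vertex of $P$ to $k$ distinct core vertices.

\begin{lemma}\label{lem:gadget}
The set $\Gamma(P)$ is full, and its vertex set consists of $P$ and the core.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:gadget}.
\end{IEEEproof}

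An \emph{instance} is a triple $(\mB,J,A)$. Here $\mB$ is a family of subsets of $V$, called \emph{bodies}, $J\subseteq E$, and $A$ is a list of edges from $E\setminus J$. We require that
\[
\widehat J=J\cup\bigcup_{P\in\mB}\Gamma(P)
\]
be sparse, where each body has its own core. The \emph{answer} is the set of edges accepted in the greedy extension of $\widehat J$ by $A$. The \emph{size} of the instance is $|\mB|+|J|+|A|$.

Suppose that a vertex of a body belongs to no other body and is not an end of an edge of $J\cup A$. By Lemma~\ref{lem:replace}, removing it from the body does not change the answer. An instance is \emph{trimmed} if all such vertices have been removed.

\begin{lemma}\label{lem:size}
In a trimmed instance, $\sum_{P\in\mB}|P|\le4|\mB|+2|J|+2|A|$. Hence $|\widehat J\cup A|$ is at most $O(k^2)$ times the size of the instance.
\end{lemma}
\begin{IEEEproof}
Let $b=|\mB|\ge1$, let $Z$ be the union of the bodies, and let $t(v)$ be the number of bodies containing $v$. The union of the sets $\Gamma(P)$ is sparse, so
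\[
\sum_{P\in\mB}\big(k(2k+|P|)-\ell\big)\le k(2kb+|Z|)-\ell .
\]
This gives $\sum_{v\in Z}(t(v)-1)\le\ell(b-1)/k<2b$. The vertices with $t(v)\ge2$ therefore contribute at most $4b$ to $\sum_v t(v)=\sum_P|P|$. Each vertex with $t(v)=1$ is an end of an edge of $J\cup A$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:weight}]
We solve trimmed instances recursively, starting with $(\emptyset,\emptyset,E)$. An instance with an empty list is dropped, and one with $|A|=1$ is solved by Theorem~\ref{thm:base}. Otherwise, split $A$ into its first half $A_1$ and its second half $A_2$. By Theorems~\ref{thm:base} and~\ref{thm:comp}, find a base $B$ of $\widehat J\cup A_1$ containing $\widehat J$, and the components of $B$.

Call a component \emph{active} if an edge of $A_1$ lies inside it. The vertex set of each $\Gamma(P)$ is tight in $B$, so all the edges of $\Gamma(P)$ lie inside the same component. Call $P$ \emph{inner} if this component is active. Call an edge of $J\cup A_1$ \emph{inner} if it lies inside an active component. The other bodies and the other edges of $J\cup A_1$ are \emph{outer}. We form two instances, trim them, and solve them recursively.
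\begin{itemize}
\item The \emph{left} instance consists of the inner bodies, the inner edges of $J$, and the list of inner edges of $A_1$.
\item The \emph{right} instance has as its bodies the outer bodies and one new body $X\cap V$ for each active component $X$. Its edge set consists of the outer edges of $J\cup A_1$, and its list is $A_2$.
\end{itemize}
We claim that the answer consists of the outer edges of $A_1$ and the answers of these two instances.

Consider $A_1$ first. By Proposition~\ref{prop:tight}, each edge of $A_1\setminus B$ lies inside a component, which is then active, and so does its fundamental circuit with respect to $B$. Hence every edge of $\widehat J\cup A_1$ that lies inside no active component belongs to $B$ and to no fundamental circuit. Such an edge lies in no circuit of $\widehat J\cup A_1$. The greedy extension accepts it if it is in $A_1$, and deleting it affects no other decision on $A_1$. Deleting all these edges leaves exactly the left instance.

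Next consider $A_2$. The decisions on $A_2$ depend only on the span of $\widehat J\cup A_1$, so they are those of the greedy extension of $B$ by $A_2$. Let $X$ be an active component. By Proposition~\ref{prop:tight}, $B[X]$ is full and has vertex set $X$. If $X$ contains a core vertex of some $\Gamma(P)$, then it contains an edge of $B$ at that vertex, and hence all of $\Gamma(P)$. Thus the edges of $B\cup A_2$ outside $B[X]$ meet $X$ only in $X\cap V$. By Lemma~\ref{lem:replace}, replacing $B[X]$ by $\Gamma(X\cap V)$ preserves sparsity and changes no decision. Doing this for each active component in turn produces the right instance. This proves the claim.

The recursion has depth at most $\lceil\log_2m\rceil$, and the lists at each depth are disjoint. Each body and each edge of an instance passes to at most one of the two new instances. The number of new bodies is at most $|A_1|$, because an edge lies inside at most one component. So the instances at depth $h$ have total size at most $(h+1)m$. By Lemma~\ref{lem:size}, the graphs $\widehat J\cup A$ have $\tO(m)$ edges in total over the whole recursion. Forming and trimming the two new instances takes time near-linear in $|\widehat J\cup A|$. Theorems~\ref{thm:base}, \ref{thm:comp} and~\ref{thm:flow} now give the stated bounds.
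\end{IEEEproof}

\subsection{Redundant Edges and Global Rigidity}

\begin{thm}\label{thm:red}
Given an admissibly oriented base $I$ of $E$, all the redundant edges can be found in $\tO(m)$ time.
\end{thm}

By Proposition~\ref{prop:tight}, the redundant edges are those of $E\setminus I$ and those of the sets $I[T(f)]$ with $f\in E\setminus I$. Listing these sets separately could take quadratic time, so we compute their unions directly.

Let $\rho_1,\dots,\rho_q$ be patterns of size one or two in an $r$-connected network, each with $\mincut(\rho_i)=r$. Group the sets $K(\rho_i)$ by the transitive closure of intersection, and call the union of a group a \emph{cluster}.

\begin{prop}\label{prop:clusters}
The clusters are disjoint critical sets, and every arc inside a cluster lies inside one of the sets $K(\rho_i)$. If the network has $a$ arcs and $r\le k$, the clusters can be found in $\tO(a+|W|+q)$ time.
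\end{prop}
\begin{IEEEproof}
Order the sets of a group so that each meets the union of the earlier ones. By~\eqref{eq:submod}, each successive union is critical, and no arc joins the two differences. The first statement follows by induction.

For the algorithm, keep a queue of pairs, initially the patterns; a pair may consist of one vertex taken twice. To process $\{x,y\}$, do the following.
\begin{itemize}
\item For each $i$, mark the unmarked arcs on the path of $T_i$ between $x$ and $y$, and enqueue the pair of ends of each newly marked arc.
\item For each of $x$ and $y$ that is seen for the first time, enqueue the pair of ends of each free arc entering it.
\end{itemize}
Regard the processed pairs as the edges of a graph, and output its connected components.

By Lemma~\ref{lem:crit} and induction, each processed pair lies in one cluster. Hence each output set lies in one cluster. On the other hand, an output set is connected in every $T_i$ and is entered by no free arc, so it is critical. It contains at least one pattern, and it contains $K(\rho_i)$ for each pattern $\rho_i$ that it meets. Since the output sets are disjoint, they are the clusters.

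Each arc is enqueued at most once. To skip the marked arcs, root $T_i$ at $s$ and keep its marked subtrees in a union-find structure, together with their top vertices. While $x$ and $y$ lie in different marked subtrees, mark the arc above the deeper of the two top vertices, breaking ties arbitrarily. This arc lies on the path between $x$ and $y$. The time bound follows.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:red}]
If $\ell\le k$, apply Proposition~\ref{prop:clusters} to $N(I)$, with the two ends of each $f\in E\setminus I$ as a pattern. The smallest critical set of this pattern is $T(f)$. So the redundant edges of $I$ are those inside the clusters.

Let $\ell>k$, and construct the pieces of $I$. For a piece $(W,c)$, \emph{select} each $f\in E\setminus I$ that lies inside a component of $I[W]$ but inside no component of $I[W-c]$. This takes two applications of Theorem~\ref{thm:comp}, restricted to the edges inside $W$. An edge $f$ is selected if and only if $c\in T(f)\subseteq W$. By Lemma~\ref{lem:cover}, every $f\in E\setminus I$ is selected in some piece.

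For each selected $f$, let $\rho_f$ be the set of its ends other than $c$. By Proposition~\ref{prop:pin}, $K(\rho_f)=T(f)-c$ in $N(W,c)$. Compute the clusters of these patterns, and report $I[Z+c]$ for each cluster $Z$. An edge of $I[Z+c]$ is either an arc inside $Z$ or joins $c$ to a vertex of $Z$. In both cases it belongs to $I[T(f)]$ for some selected $f$. Conversely, $I[T(f)]$ is reported for every selected $f$. Since every vertex lies in $O(k\log n)$ pieces, the total time is $\tO(m)$.
\end{IEEEproof}

\begin{cor}\label{cor:rigid}
For a simple graph $G$, each of the following can be done deterministically in $m^{1+o(1)}$ time:
\begin{enumerate}
\item decide whether $G$ is generically rigid in the plane, and find its rigid components and redundant edges;
\item find a minimum-weight minimally rigid spanning subgraph, if $G$ is rigid;
\item given an ordering of the edges, find the rigidity rank of every prefix;
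\item decide whether $G$ is generically globally rigid in the plane.
\end{enumerate}
\end{cor}
\begin{IEEEproof}
Take $(k,\ell)=(2,3)$. By~\cite{PG,Laman}, $G$ is rigid if and only if its rank is $2n-3$. Its rigid components are the components of any base~\cite{BJ,LS}. So 1) follows from Theorems~\ref{thm:flow}, \ref{thm:comp}, \ref{thm:base} and~\ref{thm:red}. Parts 2) and 3) follow from Theorem~\ref{thm:weight}, since the rank of a prefix is the number of accepted edges in it.

By~\cite{Hendrickson,Connelly,JJ}, $G$ is generically globally rigid in the plane if and only if it is a complete graph on at most three vertices, or it is $3$-connected and remains rigid after the deletion of any one edge. The last condition says that $G$ is rigid and all its edges are redundant. Finally, $3$-connectivity can be tested in linear time~\cite{HT}.
\end{IEEEproof}

\begin{cor}
In an edge-weighted graph, $k$ edge-disjoint spanning trees of minimum total weight can be found, if they exist, deterministically in $k^{O(1)}m^{1+o(1)}$ time.
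\end{cor}
\begin{IEEEproof}
Take $\ell=k$. The trees exist if and only if the rank is $k(n-1)$, and their unions are then the bases~\cite{NW}. Find a minimum-weight base $B$ and orient it admissibly. Applying Theorem~\ref{thm:gabow} to $N(B)$ and deleting $s$ partitions $B$ into $k$ forests, each of which must be a spanning tree.
\end{IEEEproof}

\section{Conclusion}\label{sec:concl}

We have shown that generic rigidity and global rigidity in the plane can be decided in deterministic almost-linear time, and that a minimum-weight base of any count matroid with fixed parameters $0\le\ell<2k$ can be found within the same bound. The components of an independent set are described by primary minimum cuts in networks of near-linear total size. Discarding the edges that these cuts dominate guarantees the progress in~\eqref{eq:progress}, and replacing the components by small graphs allows arbitrary weights.

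Two questions are left open. Our algorithms need the whole edge list in advance, whereas the pebble game can answer after each insertion; we do not know whether almost-linear total time is possible in that online setting. Also, the only steps that exceed near-linear time are the maximum flow computations, and it would be useful to know whether they can be avoided for $(k,\ell)=(2,3)$.

\appendices

\section{Proof of Proposition~\ref{prop:tight}}\label{app:tight}

For 1), we have
\[
|F[X\cup Y]|+|F[X\cap Y]|\ge|F[X]|+|F[Y]|=\big(k|X\cup Y|-j\big)+\big(k|X\cap Y|-j\big).
\]
Sparsity bounds each term on the left by the corresponding term on the right, so both sets are tight. The statements about components follow from their maximality.

For 2), if $|X|=2$, then $F[X]$ has $2k-j\ge1$ edges. If $|X|\ge3$ and a vertex $v\in X$ meets no edge of $F[X]$, then $|F[X-v]|=k|X|-j>k|X-v|-j$, contrary to sparsity.

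For 3), the set $F+f$ violates the inequality for $X$ exactly when $X$ is tight in $F$ and contains both ends of $f$. By 1), such sets are closed under intersection, so there is a smallest one, $T(f)$, if there is any. For $e\in F$, the set $F+f-e$ is sparse if and only if $e$ lies inside all of them, i.e., $e\in F[T(f)]$. This identifies the circuit.

\section{Proof of Lemma~\ref{lem:gadget}}\label{app:gadget}

The core carries $k(2k-1)+k-\ell=k\cdot2k-\ell$ edges. For $2\le x\le2k-1$, the inequality $(x-2)(x-2k+1)\le0$ is equivalent to $\binom{x}{2}\le kx-(2k-1)$. So a set of $x$ core vertices contains at most
\[
kx-(2k-1)+\max\{0,k-\ell\}\le kx-\ell
\]
edges. Thus the core is sparse and tight.

Now add the vertices of $P$ one at a time. Each adds one vertex and $k$ edges, so the total count stays tight. A set of at least three vertices containing the new vertex gains at most $k$ edges from it, and a set of two such vertices contains at most $1\le2k-\ell$ edge. Hence sparsity is preserved. By Proposition~\ref{prop:tight}, every vertex is an end of some edge.

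\end{document}
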